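\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\ff}{\mathfrak f}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\nz}{\zeta^{\triangleleft}}
\newcommand{\na}{\alpha^{\triangleleft}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\codim}{codim}

\title{Normal subgroup growth in free nilpotent groups\\ of arbitrary class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Voll determined the degree of polynomial normal subgroup growth of the free nilpotent groups of class two. We determine it for the free nilpotent group $F_{c,d}$ of every class $c\ge3$ on $d\ge5$ generators. We also determine the order of the leading pole of the normal zeta function, and obtain an asymptotic formula with a power saving. The results extend to direct powers and to base extensions by number rings. For $d=2,3,4$ we give upper and lower bounds whose ratio is less than $1.6$ for large~$c$.
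\end{abstract}

\section{Introduction}

For a finitely generated torsion-free nilpotent group $G$ let
\[
\nz_G(s)=\sum_{H\triangleleft_f G}|G:H|^{-s}=\prod_p\nz_{G,p}(s)
\]
be its normal zeta function, and let $\na(G)$ be its abscissa of convergence. This is the degree of polynomial growth of the number of normal subgroups of index at most $x$. Let $F_{c,d}$ and $\ff_{c,d}$ be the free nilpotent group and the free nilpotent Lie ring of class $c$ on $d$ generators.

\subsection*{Previous results}

Grunewald, Segal and Smith \cite{GSS} introduced these zeta functions and bounded $\na(F_{2,d})$. Voll \cite{V05} computed all local factors for $F_{2,d}$. He deduced that
\begin{equation}\label{eq:voll}
\na(F_{2,d})=\max\left\{d,\ \frac{k\bigl(\binom{d+1}2-k\bigr)+1}{d+k}\ :\ 1\le k<\binom d2\right\}
\end{equation}
and that the leading pole is simple. The lower bound in \eqref{eq:voll} had been observed by Paajanen; see \cite{Pa}. Carnevale, Schein and Voll \cite{CSV} extended the local formulae, still in class two, to direct products and to number rings at unramified primes.

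Much less is known for $c\ge3$. Woodward computed the zeta function of $\ff_{3,2}$; see \cite{dSW}. Lee and Voll \cite{LV} counted the \emph{graded} ideals of $\ff_{3,3}$ and $\ff_{4,2}$. Voll \cite{V19} proved local functional equations for all $(c,d)$. Du Sautoy and Lee \cite{dSL} have recently announced that the uniformity conjecture of \cite{GSS} fails for $F_{8,2}$, so uniform local formulae like those of \cite{V05} cannot be expected in general.

To my knowledge, $\na(F_{c,d})$ has not been determined for any pair with $c\ge3$ other than $(3,2)$. The best general bounds I know of are
\[
\na(F_{2,d})\le\na(F_{c,d})\le h-1,
\]
where $h$ is the Hirsch length. The upper bound is due to Sulca \cite[Theorem A]{Su}.

\subsection*{New results}

Let $W_d(i)$ be the rank of the degree-$i$ part of the free Lie ring on $d$ generators. It is determined by Witt's formula $\sum_{j\mid i}jW_d(j)=d^i$. Fix an integer $g\ge1$; the group $F_{c,d}$ itself corresponds to $g=1$. Put
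\[
m_i=gW_d(i),\qquad n_i=m_1+\dots+m_i,\qquad N_i=n_1+\dots+n_i,
\]
\[
n=n_c,\qquad N=N_{c-1}=\sum_{i=1}^{c}(c-i)m_i .
\]
Define
\begin{equation}\label{eq:alpha}
\alpha=\max_{k\in\{0,1,\dots,n\}}\frac{k(n-k)+1}{N+k},
\end{equation}
and let $\KK$ be the set of those $k$ at which the maximum is attained.

\begin{thmx}\label{thm:A}
Let $c\ge3$ and $d\ge5$. Let $G=F_{c,d}$ and $g=1$. More generally, let $G$ be any finitely generated torsion-free nilpotent group with rational Mal'cev Lie algebra $\ff_{c,d}\otimes\mathcal A$, where $\mathcal A$ is a commutative unital $\Q$-algebra of dimension $g$.
\begin{enumerate}
\item[\rm(a)] $\na(G)=\alpha$.
\item[\rm(b)] There is a Dirichlet series $H(s)$, absolutely convergent for $\operatorname{Re}s\ge\alpha-\varepsilon$ for some $\varepsilon>0$, such that $H(\alpha)>0$ and
\[
\nz_G(s)=H(s)\prod_{k\in\KK}\zeta\bigl((N+k)s-k(n-k)\bigr).
\]
\item[\rm(c)] The order $|\KK|$ of the pole at $s=\alpha$ is $2$ if $N(N+n)=u^2+u+1$ for some integer $u\ge0$, and is $1$ otherwise. For $c=3$ it is always $1$.
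\item[\rm(d)] The number of normal subgroups of index at most $x$ in $G$ is $x^\alpha Q(\log x)+O(x^{\alpha-\varepsilon'})$, where $\varepsilon'>0$ and $Q$ is a polynomial of degree $|\KK|-1$ with positive leading coefficient.
\end{enumerate}
\end{thmx}

The theorem covers the direct powers $F_{c,d}^{\,g}$ and the free nilpotent groups over rings of integers of number fields of degree $g$. For $c=2$ and $g=1$ the fractions in \eqref{eq:alpha} are those in \eqref{eq:voll}. As examples,
\[
\na(F_{3,5})=\frac{685}{39},\qquad \na(F_{4,5})=\frac{9451}{145}.
\]
The Hirsch lengths of these two groups are $55$ and $205$.

I do not determine the exact abscissa for $d\in\{2,3,4\}$. For these values the following weaker statement holds.

\begin{thmx}\label{thm:B}
Let $d\ge2$ and $g=1$. Then $\na(F_{c,d})\ge\alpha$ for all $c\ge3$, and
\[
\frac{\sqrt d-1}{\sqrt d+1}\le\liminf_{c\to\infty}\frac{\na(F_{c,d})}{n_c}
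\le\limsup_{c\to\infty}\frac{\na(F_{c,d})}{n_c}\le\frac{\sqrt{d+1}-1}{\sqrt{d+1}+1}.
\]
\end{thmx}

\subsection*{Method}

The lower bound counts subspaces of one layer of the lower $p$-central series. This idea goes back to Higman's enumeration of $p$-groups \cite{Hi}, and in class two it gives Paajanen's bound.

For the upper bound we sort the ideals $I$ of the $p$-adic Lie ring $L$ by the preimage $J$ of the centre of $L/I$, in the spirit of \cite[Lemma 6.1]{GSS}. As in \cite{V05}, we count the ideals in each class with Birkhoff's formula. The new ingredient is a stability estimate. We rescale $J$ using the grading, and show that its distance from $L$ then reduces its contribution by more than enough to offset the number of choices for $J$. This rests on an expansion inequality for free Lie algebras, Lemma~\ref{lem:exp}.

\section{Preliminaries}

\subsection*{Quoted results}

Let $G$ be an infinite finitely generated torsion-free nilpotent group.

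\begin{itemize}
\item[(F1)] \cite[Theorem 4.1]{GSS}. Let $\mathfrak g$ be a Lie ring that is a full lattice in the rational Mal'cev Lie algebra of $G$. For almost all $p$, the factor $\nz_{G,p}(s)$ equals $\sum_I|\mathfrak g\otimes\Z_p:I|^{-s}$, the sum being over the ideals of finite index.

\item[(F2)] \cite[\S\S4--5]{dSG}; see also \cite[Theorem 2.2(2)]{Su}. Every local factor $\nz_{G,p}$ has abscissa of convergence strictly smaller than $\na(G)$. In particular, deleting finitely many local factors does not change the abscissa.
\end{itemize}

For a finitely generated $\Z_p$-module $T$ put $r_j(T)=\dim_{\F_p}p^{j-1}T/p^jT$ for $j\ge1$.

\begin{itemize}
\item[(F3)] Birkhoff's formula \cite[Lemma 1.4.1]{Bu}. Let $r_j=r_j(T)$, and let $k_1\ge k_2\ge\cdots$ be a partition with $k_j\le r_j$. The number of submodules $T'\le T$ with $r_j(T/T')=k_j$ for all $j$ is
\[
\prod_{j\ge1}p^{k_j(r_j-k_j)}\binom{r_j-k_{j+1}}{k_j-k_{j+1}}_{p^{-1}}
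\ \le\ \prod_{j:\,k_j>0}4\,p^{k_j(r_j-k_j)}.
\]
\end{itemize}

The formula is usually stated for subgroups of a given type in a finite group. The form above follows by passing to $T/p^bT$ for large $b$ and dualizing. The inequality uses $\prod_{i\ge1}(1-2^{-i})^{-1}<4$.

Write $x_+=\max(x,0)$ and $f_s(r)=\frac14(r-s)_+^2$. For $k\ge0$ we have $k(r-k)\le sk+f_s(r)$. There are at most $2^b$ partitions of $b$. Hence (F3) gives, for real $s$,
\begin{equation}\label{eq:birk}
\#\{T'\le T:|T:T'|=p^b\}\le 8^b\,p^{\,sb+\sum_jf_s(r_j(T))}.
\end{equation}

\subsection*{The number $\alpha$}

Put
\[
\sigma=\bigl(\sqrt{N+n}-\sqrt N\bigr)^2,\qquad \kappa=\sqrt{N(N+n)}-N .
\]
Direct computation gives
\begin{equation}\label{eq:id}
n=\sigma+2\kappa,\qquad f_\sigma(n)=\kappa^2=\sigma N,\qquad
\frac{k(n-k)+1}{N+k}=\sigma+\frac{1-(k-\kappa)^2}{N+k}.
\end{equation}
Therefore
\begin{equation}\label{eq:as}
\sigma<\alpha\le\sigma+1/N,\qquad \KK\subseteq\{\lfloor\kappa\rfloor,\lceil\kappa\rceil\}.
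\end{equation}

\subsection*{Local notation}

Let $d\ge2$ and $c\ge3$. Choose an order $\mathcal O$ in $\mathcal A$ and put
\[
L=\ff_{c,d}\otimes\mathcal O\otimes\Z_p=L_1\oplus\dots\oplus L_c,\qquad L'=L_2\oplus\dots\oplus L_c .
\]
The degree-$i$ part $L_i$ has rank $m_i$. We write $\LL,\LL_i,\LL'$ for the corresponding $\Q_p$-spaces. We put $\LL_{\le i}=\LL_1\oplus\dots\oplus\LL_i$, and let $\pi:\LL\to\LL_1$ be the projection.

Let $x_1,\dots,x_d$ be the free generators and put $X_\nu v=[v,x_\nu\otimes1]$. For a submodule or subspace $M$ put $XM=\sum_\nu X_\nu M$. Then $XL_i=L_{i+1}$ for $i<c$, and $XL=L'$. As a module for the operators $X_\nu$, the ring $L$ is a direct sum of $g$ copies of $\ff_{c,d}\otimes\Z_p$.

Lattices always have full rank in the space concerned. For a lattice $M$ in $\LL$ put
\[
\ind M=\log_p|L:L\cap M|-\log_p|M:L\cap M|.
\]
For lattices in $\LL_i$ we define $\ind$ in the same way, relative to $L_i$. One has
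\begin{equation}\label{eq:mod}
\ind(M+M')+\ind(M\cap M')=\ind M+\ind M'.
\end{equation}

Throughout, $p$ is sufficiently large in terms of the fixed data, and implied constants do not depend on $p$.

\section{Expansion in free Lie algebras}

Put
\[
\eta_i=\frac{(d-1)i+2-2\cos(2\pi/i)}{i+1}\qquad(i\ge1).
\]
In particular $\eta_1=(d-1)/2=m_2/m_1$ and $\eta_2=2(d+1)/3=m_3/m_2$.

\begin{lemma}\label{lem:exp}
Let $V$ be a subspace of the degree-$i$ part of the complex free Lie algebra on $x_1,\dots,x_d$. Then $\dim XV\ge\eta_i\dim V$. For large $p$ and $i<c$, the same inequality holds for every subspace $V$ of $L_i/pL_i$.
\end{lemma}

\begin{proof}
Let $E=\C^d$, with orthonormal basis $x_1,\dots,x_d$. Embed the free Lie algebra in the tensor algebra of $E$. Let $\rho_j$ be the unitary operator on $E^{\otimes j}$ that moves the last tensor factor to the front. Since $[v,x]=(1-\rho_{i+1})(v\otimes x)$, we have
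\[
\dim XV=d\dim V-\dim D,\qquad D=(V\otimes E)\cap\ker(1-\rho_{i+1}).
\]

The orthogonal projection onto $\ker(1-\rho_{i+1})$ is $\frac1{i+1}\sum_{u=0}^i\rho_{i+1}^u$. Its compression to $V\otimes E$ is positive semidefinite and is the identity on $D$. Taking the trace, with $v$ running over an orthonormal basis of $V$, gives
\begin{equation}\label{eq:trace}
\dim D\le\frac1{i+1}\sum_v\sum_{u=0}^i\operatorname{Re}S_u(v),\qquad
S_u(v)=\sum_{\nu=1}^d\bigl\langle\rho_{i+1}^u(v\otimes x_\nu),\,v\otimes x_\nu\bigr\rangle .
\end{equation}

Clearly $S_0(v)=d$. For $1\le u\le i$, the permutation underlying $\rho_{i+1}^u$ moves the last position. Deleting that position from its cycle gives a permutation operator $\omega_u$ on $E^{\otimes i}$. Expanding in the basis of words shows that $S_u(v)=\langle\omega_uv,v\rangle$. Hence $|S_u(v)|\le1$. For $i=1$ we obtain $\dim D\le\frac{d+1}2\dim V$, as required.

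Let $i\ge2$. Then $\omega_1=\rho_i$ and $\omega_i=\rho_i^{-1}$. A Lie element $v$ of degree $i$ is a sum of brackets $[w,x_\nu]$. So it lies in the image of $1-\rho_i$, and is therefore orthogonal to the fixed space of $\rho_i$. The remaining eigenvalues of $\rho_i$ are nontrivial $i$-th roots of unity. Hence $\operatorname{Re}S_1(v)$ and $\operatorname{Re}S_i(v)$ are at most $\cos(2\pi/i)$. Now \eqref{eq:trace} gives
\[
\dim D\le\frac{d+i-2+2\cos(2\pi/i)}{i+1}\dim V=(d-\eta_i)\dim V .
\]

The maps $X_\nu$ have integer matrices. So, for fixed $d$ and $i$, the assertion just proved is a first-order sentence in the language of fields. By the Lefschetz principle it holds over $\overline{\F}_p$, and hence over $\F_p$, for large $p$. This settles the case $g=1$.

For general $g$, filter $L/pL$ by the partial sums of its $g$ summands. If $V$ has graded pieces $V^{(1)},\dots,V^{(g)}$, then the graded pieces of $XV$ contain $XV^{(1)},\dots,XV^{(g)}$. The inequality follows by summing.
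\end{proof}

Put $\xi_1=\eta_1$, $\xi_2=\eta_2$, and $\xi_i=d$ for $i\ge3$. For $V\le L_i/pL_i$ and $i<c$ we then have
\begin{equation}\label{eq:codim}
\codim XV\le\xi_i\codim V .
\end{equation}
For $i\le2$ this follows from Lemma~\ref{lem:exp} and $m_{i+1}=\eta_im_i$. For $i\ge3$ it follows from $XL_i=L_{i+1}$.

\begin{lemma}\label{lem:explat}
Let $i<c$ and let $M$ be a lattice in $\LL_i$. If $M\supseteq L_i$, then $-\ind XM\ge\eta_i(-\ind M)$. If $M\subseteq L_i$, then $\ind XM\le\xi_i\ind M$.
\end{lemma}

\begin{proof}
For $j\in\Z$ let $V_j(M)$ be the image of $p^jM\cap L_i$ in $L_i/pL_i$. Then $XV_j(M)\subseteq V_j(XM)$. By the elementary divisor theorem,
\[
-\ind M=\sum_{j\ge1}\dim V_j(M)\quad\text{if }M\supseteq L_i,\qquad
\ind M=\sum_{j\le0}\codim V_j(M)\quad\text{if }M\subseteq L_i.
\]
The same formulae hold for $XM$. Apply Lemma~\ref{lem:exp} or \eqref{eq:codim} to each term.
\end{proof}

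\section{Two invariants of a lattice}

Let $M$ be a lattice in $\LL$. Then $XM$ is a lattice in $\LL'$, so $\Phi(M)=\pi M\oplus XM$ is a lattice in $\LL$. Define
\[
\df M=\ind M-\ind(M+XM),\qquad \mu(M)=\ind\Phi(M)-\ind M .
\]

Let $\delta$ be the linear map of $\LL$ that multiplies $\LL_i$ by $p^{c-i}$. Then
\begin{equation}\label{eq:delta}
X_\nu\delta=p\,\delta X_\nu,\qquad \ind\delta M=\ind M+N .
\end{equation}
The next lemma explains the role of the two invariants.

\begin{lemma}\label{lem:type}
Let $J$ be a lattice with $XJ\subseteq J$, and put $r_j=r_j(J/XJ)$. Then $n\ge r_1\ge r_2\ge\dots\ge n_1$ and $\sum_j(r_j-n_1)=\mu(J)$. For any integer $e\ge0$, the lattice $K=\delta^{-e}J$ satisfies
\[
\sum_{j\le e}(n-r_j)=\df K,\qquad \sum_{j>e}(r_j-n_1)=\mu(K)+\df K .
\]
\end{lemma}

\begin{proof}
The module $J/XJ$ has torsion-free rank $n_1$. Its torsion submodule is $(J\cap\LL')/XJ$. Since $\ind J=\ind\bigl(\pi J\oplus(J\cap\LL')\bigr)$, this submodule has order $p^{\mu(J)}$. This proves the first assertions.

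By \eqref{eq:delta} we have $XJ+p^eJ=p^e\delta^e(XK+K)$. Therefore
\[
\sum_{j\le e}r_j=\log_p|J:XJ+p^eJ|=en-\df K.
\]
Also $\Phi(J)=\delta^e(\pi K\oplus p^eXK)$, so $\mu(J)=\mu(K)+e(n-n_1)$. Subtracting $\sum_{j\le e}(r_j-n_1)=e(n-n_1)-\df K$ gives the last identity.
\end{proof}

\begin{lemma}\label{lem:split}
For a lattice $K$ put $K^+=K+L$ and $K^-=K\cap L$. Then
\[
\ind K=\ind K^++\ind K^-,\qquad \df K\ge\df K^+,\qquad \mu(K)\le\mu(K^+)+\mu(K^-).
\]
\end{lemma}

\begin{proof}
The first statement is \eqref{eq:mod}. Since $XL\subseteq L$, the group $(K+XK)/K$ maps onto $(K^++XK^+)/K^+$, which gives the second.

Finally, $\Phi(L)=L$. So $\Phi(K^+)=\Phi(K)+L$ and $\Phi(K^-)\subseteq\Phi(K)\cap L$. By \eqref{eq:mod} we get $\ind\Phi(K)\le\ind\Phi(K^+)+\ind\Phi(K^-)$, which gives the third statement.
\end{proof}

For a lattice $M$ let $M_i$ be the projection of $M\cap\LL_{\le i}$ to $\LL_i$. Then $\ind M=\sum_i\ind M_i$. Put
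\[
\Delta_i(M)=\ind M_{i+1}-\ind X(M_i)\qquad(1\le i\le c-1).
\]

\begin{lemma}\label{lem:gr}
For every lattice $M$ we have $\df M\ge\sum_i\Delta_i(M)_+$ and $\mu(M)\le-\sum_i\Delta_i(M)$.
\end{lemma}

\begin{proof}
Suppose $v\in M\cap\LL_{\le i}$ has degree-$i$ component $v_i$. Then $X_\nu v$ lies in $\LL_{\le i+1}$ and has degree-$(i+1)$ component $X_\nu v_i$. Hence
\[
(M+XM)_{i+1}\supseteq M_{i+1}+X(M_i),\qquad \Phi(M)_{i+1}\supseteq X(M_i).
\]
Both $(M+XM)_1$ and $\Phi(M)_1$ contain $M_1$. Summing the indices over all degrees gives both claims.
\end{proof}

Call a lattice \emph{normalized} if it is the direct sum of $L_c$ and a lattice in $\LL_{\le c-1}$. Every lattice between $L_c$ and $L$ is normalized. The property is preserved by $\delta^{\pm1}$ and by $K\mapsto K^\pm$. Put
\[
\xi=\frac{2d-1}3\quad\text{if }c=3,\qquad \xi=d-1\quad\text{if }c\ge4 .
\]

\begin{lemma}\label{lem:sub}
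If $M\subseteq L$ is normalized, then $\mu(M)\le\xi\ind M$.
\end{lemma}

\begin{proof}
Put $A_i=\ind M_i\ge0$, so that $A_c=0$. Lemmas~\ref{lem:gr} and~\ref{lem:explat} give
\[
\mu(M)\le\sum_{i=1}^{c-1}(\xi_iA_i-A_{i+1})=\xi_1A_1+\sum_{i=2}^{c-1}(\xi_i-1)A_i .
\]
Every coefficient on the right is at most $\xi$.
\end{proof}

\section{The main estimate}

For $e\ge0$ put $\Lambda_e=\delta^eL=\bigoplus_ip^{e(c-i)}L_i$. Then $\ind\Lambda_e=eN$ and $[\Lambda_e,L]=X\Lambda_e=p^e\delta^eL'$. Thus
\begin{equation}\label{eq:Lambda}
\Lambda_e/X\Lambda_e\cong\Z_p^{\,n_1}\oplus(\Z/p^e)^{n-n_1}.
\end{equation}
Call a lattice $I$ \emph{standard} if $X\Lambda_e\subseteq I\subseteq\Lambda_e$ for some $e\ge0$. Standard lattices are ideals. We shall show that the other ideals are negligible.

We need the following purely numerical lemma, which is proved in Section~\ref{sec:num}. It is the only place where $d\ge5$ is used.

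\begin{lemma}\label{lem:num}
Let $d\ge5$ and $c\ge3$. There are real numbers $0\le y\le\kappa$ and $0\le\theta_0\le\theta_1\le\theta_2$ such that
\begin{align}
\theta_2&\le(\kappa+y)/2,\tag{C1}\\
y^2&\le\theta_0(\sigma+2y-n_1),\tag{C2}\\
\xi\theta_0&\le\sigma-n_{c-1},\tag{C3}\\
\eta_1\theta_1&\ge\sigma+n_1,\tag{C4}\\
(\eta_i-1)\theta_1&\ge\sigma+n_i\qquad(2\le i\le c-2),\tag{C5}\\
\eta_{c-1}\theta_2-\theta_1&\ge\sigma+n_{c-1}.\tag{C6}
\end{align}
In particular $\sigma\ge n_{c-1}\ge n_1+1$.
\end{lemma}

\begin{proposition}\label{prop:main}
Let $d\ge5$ and $c\ge3$. There is a constant $C$ such that, for all large $p$ and all $a\ge1$, the ring $L$ has at most $C\,16^a\,p^{\sigma a-1}$ non-standard ideals of index $p^a$.
\end{proposition}

\begin{proof}
For an ideal $I$ of index $p^a$ put
\[
J=J(I)=\{v\in L: X_\nu v\in I\text{ for all }\nu\}.
\]
Then $XJ\subseteq I\subseteq J$ and $L_c\subseteq J$. Let $r_j=r_j(J/XJ)$. By \eqref{eq:birk}, the number of ideals of index $p^a$ that give rise to a fixed $J$ is at most
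\begin{equation}\label{eq:fibre}
8^a\,p^{\sigma a+w(J)},\qquad\text{where}\quad w(J)=\sum_jf_\sigma(r_j)-\sigma\ind J .
\end{equation}

\smallskip\noindent\emph{Step 1: rescaling.}
Put $r_*=\sigma+2y$, so that $n_1<r_*\le n$. Let $e$ be the number of $j$ with $r_j>r_*$, and let $K=\delta^{-e}J$. This lattice is normalized. If $K=L$, then $J=\Lambda_e$ and $I$ is standard.

Since $J\supseteq p^aL$, we have $XJ\supseteq p^aL'$. So the torsion of $J/XJ$ is killed by $p^a$. Hence $r_j=n_1$ for $j>a$, and $e\le a$.

For $r_*\le r\le n$, the identities \eqref{eq:id} and (C1) give
\[
f_\sigma(r)=\sigma N-\tfrac14(n-r)(n+r-2\sigma)\le\sigma N-\theta_2(n-r).
\]
For $n_1\le r\le r_*$ we have $f_\sigma(r)\le\theta_0(r-n_1)$. This follows from convexity and (C2), because $f_\sigma(n_1)=0$ and $f_\sigma(r_*)=y^2$.

Apply the first bound for $j\le e$ and the second for $j>e$. Use Lemma~\ref{lem:type} and $\ind J=\ind K+eN$. The terms $e\sigma N$ cancel, and we get
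\begin{equation}\label{eq:w1}
w(J)\le-\sigma\ind K-(\theta_2-\theta_0)\df K+\theta_0\,\mu(K).
\end{equation}

\smallskip\noindent\emph{Step 2: the loss.}
Put $A=\ind K^-$, $B_i=-\ind (K^+)_i$ and $B=\sum_iB_i$. These are non-negative integers. We have $B_c=0$ and $\ind K=A-B$. Moreover $A=B=0$ only if $K=L$.

By Lemma~\ref{lem:explat}, the numbers $\Delta_i=\Delta_i(K^+)$ satisfy $\Delta_i\ge\eta_iB_i-B_{i+1}$. For any real $\Delta$ and any $\theta\in[\theta_0,\theta_2]$ one has $(\theta_2-\theta_0)\Delta_++\theta_0\Delta\ge\theta\Delta$. Lemma~\ref{lem:gr} and (C4)--(C6) therefore give
\begin{align*}
(\theta_2-\theta_0)\df K^+-\theta_0\,\mu(K^+)
&\ge\theta_1\sum_{i=1}^{c-2}\Delta_i+\theta_2\Delta_{c-1}\\
&\ge\eta_1\theta_1B_1+\sum_{i=2}^{c-2}(\eta_i-1)\theta_1B_i+(\eta_{c-1}\theta_2-\theta_1)B_{c-1}\\
&\ge\sum_{i=1}^{c-1}(\sigma+n_i)B_i .
\end{align*}
By Lemma~\ref{lem:sub} and (C3) we have $\theta_0\,\mu(K^-)\le(\sigma-n_{c-1})A$. Inserting these two bounds and Lemma~\ref{lem:split} into \eqref{eq:w1} gives
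\begin{equation}\label{eq:w2}
w(J)\le-n_{c-1}A-\sum_{i=1}^{c-1}n_iB_i .
\end{equation}

\smallskip\noindent\emph{Step 3: the number of choices.}
A lattice of rank $r$ has $(p^r-1)/(p-1)\le2p^{r-1}$ sublattices of index $p$, and the same number of overlattices of index $p$. So it has at most $(2p^{r-1})^b$ sublattices of index $p^b$, and at most as many overlattices of that index.

Fix $A,B_1,\dots,B_{c-1}$. The lattice $K^+\cap\LL_{\le i}$ has rank $n_i$, and it contains $(K^+\cap\LL_{\le i-1})\oplus L_i$ with index $p^{B_i}$. The lattice $K^+/L_c$ has rank $n_{c-1}$, and it contains $K/L_c$ with index $p^A$. So the number of normalized lattices $K$ with these invariants is at most
\begin{equation}\label{eq:count}
(2/p)^{A+B}\;p^{\,n_{c-1}A+\sum_in_iB_i}.
\end{equation}

The pair $(e,K)$ determines $J$. By \eqref{eq:fibre}, \eqref{eq:w2} and \eqref{eq:count}, the number of non-standard ideals of index $p^a$ is at most
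\[
(a+1)\,8^ap^{\sigma a}\sum_{(A,B_1,\dots,B_{c-1})\ne0}(2/p)^{A+B}
=(a+1)\,8^ap^{\sigma a}\bigl((1-2/p)^{-c}-1\bigr).
\]
The last factor is $O(1/p)$, and $a+1\le2^a$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}

\emph{Parts (a) and (b).}
Put $\lambda_k(s)=k(n-k)-(N+k)s$. Then $\lambda_k(\alpha)\le-1$, with equality exactly when $k\in\KK$. By \eqref{eq:as} we can choose $s_0$ with $\sigma<s_0<\alpha$ such that
\[
\lambda_k(s_0)\le-\tfrac34\quad(k\in\KK),\qquad \lambda_k(s_0)<-1\quad(k\notin\KK).
\]
For a series $F=\sum_ab_ap^{-as}$ put $\|F\|=\sum_a|b_a|p^{-as_0}$. This norm is submultiplicative. We claim that, for some $\gamma\in(0,\frac12]$,
\begin{equation}\label{eq:local}
\Bigl\|\nz_{G,p}(s)-1-\sum_{k\in\KK}p^{\lambda_k(s)}\Bigr\|=O(p^{-1-\gamma}).
\end{equation}
By (F1) we may count ideals of $L$. The ideal $L$ contributes $1$. We divide the others into three classes.

\smallskip
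(i) By Proposition~\ref{prop:main}, the non-standard ideals contribute a series of norm at most
\[
Cp^{-1}\sum_{a\ge1}(16p^{\sigma-s_0})^a=O\bigl(p^{-1-(s_0-\sigma)}\bigr).
\]

(ii) Every lattice $I$ with $p\Lambda_1\subseteq I\subseteq\Lambda_1$ is a standard ideal, because $X\Lambda_1\subseteq p\Lambda_1$. The number of these of index $p^{N+k}$ is
\[
\binom nk_p=p^{k(n-k)}\bigl(1+O(1/p)\bigr).
\]
They contribute $\sum_{k\in\KK}p^{\lambda_k(s)}$, up to an error allowed in \eqref{eq:local}.

\smallskip
(iii) Let $I$ be any other standard ideal, say $X\Lambda_e\subseteq I\subseteq\Lambda_e$. Let $\ell$ be the number of $j>e$ with $r_j(\Lambda_e/I)>0$. Then $(e,\ell)$ is neither $(0,0)$ nor $(1,0)$. By (F3) and \eqref{eq:Lambda}, the ideals with given $(e,\ell)$ contribute a series of norm at most $U_1^eU_2^\ell$, where
\[
U_1=4\sum_{k=0}^np^{\lambda_k(s_0)}=O(p^{-3/4}),\qquad
U_2=4\sum_{k=1}^{n_1}p^{k(n_1-k-s_0)}=O(p^{-2}).
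\]
Here we used $s_0\ge n_1+1$. The sum over the allowed pairs $(e,\ell)$ is $O(p^{-3/2})$. This proves \eqref{eq:local}.

\smallskip
Put $H_p(s)=\nz_{G,p}(s)\prod_{k\in\KK}(1-p^{\lambda_k(s)})$. By \eqref{eq:local} we have $\|H_p-1\|=O(p^{-1-\gamma})$. So, for a suitable $p_0$, the Dirichlet series $\prod_{p\ge p_0}H_p(s)$ converges absolutely for $\operatorname{Re}s\ge s_0$ and is positive at $s=\alpha$.

Each factor $\zeta(-\lambda_k(s))$ with $k\in\KK$ converges for $\operatorname{Re}s>\alpha$ and has a simple pole at $\alpha$. Hence $\prod_{p\ge p_0}\nz_{G,p}(s)$ has abscissa $\alpha$.

By (F2), $\na(G)=\alpha$, and the finitely many remaining local factors converge at some point to the left of $\alpha$. Thus $H=\prod_pH_p$ has the properties stated in (b).

\medskip\noindent\emph{Part (c).}
Put $P=N(N+n)$ and $u=N+k$. The fraction in \eqref{eq:alpha} equals
\[
2N+n-u-\frac{P-1}{u}.
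\]
It takes the same value at $u$ and $u+1$ if and only if $P=u^2+u+1$. In that case $u<\sqrt P=N+\kappa<u+1$. Together with \eqref{eq:as}, this proves the criterion.

A number $u^2+u+1$ is not divisible by $9$. It has no prime divisor congruent to $2$ modulo $3$, and hence no positive divisor congruent to $2$ modulo $3$. For $c=3$ the integer $d(d+3)/2=N/g$ divides $P$. This integer is divisible by $9$ if $3\mid d$, and is congruent to $2$ modulo $3$ otherwise. So the pole is simple.

\medskip\noindent\emph{Part (d).}
Let $k\in\KK$, $a=k(n-k)$ and $b=N+k$. The summatory function of the coefficients of $\zeta(bs-a)$ is
\[
\sum_{m^b\le x}m^a=\frac{x^\alpha}{a+1}+O(x^{\alpha-1/b}).
\]
If $|\KK|=2$, Dirichlet's hyperbola method gives the summatory function $x^\alpha(C_1\log x+C_0)$ for the product of the two factors, with $C_1>0$ and a power-saving error.

In either case we convolve with the coefficients of $H$. Since $H$ converges absolutely at $\alpha-\varepsilon$, this preserves the form of the estimate and multiplies its leading coefficient by $H(\alpha)>0$. \qed

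\section{Proof of Lemma~\ref{lem:num}}\label{sec:num}

The conditions are homogeneous, so we may take $g=1$.

\subsection*{Bounds for $\eta_i$}

For $d=5$ the values $\eta_2,\dots,\eta_7$ are
\[
4,\quad 3.75,\quad 3.6,\quad 3.56\ldots,\quad 3.57\ldots,\quad 3.59\ldots,
\]
and $\eta_i\ge32/9$ for $i\ge8$. For $d=6$ the values $\eta_2,\dots,\eta_6$ are
\[
4.66\ldots,\quad 4.5,\quad 4.4,\quad 4.39\ldots,\quad 4.42\ldots,
\]
and $\eta_i\ge35/8$ for $i\ge7$. Increasing $d$ by one increases $\eta_i$ by $i/(i+1)$. Hence, for $i\ge2$,
\begin{equation}\label{eq:eta}
\eta_i\ge3.55\quad(d=5),\qquad \eta_i\ge\frac{2d+1}3\quad(d\ge6).
\end{equation}

\subsection*{Bounds for $R_i=N_{i+1}/N_i$}

For any real $q$ we have
\begin{align*}
n_{i+1}-qn_i&=(n_i-qn_{i-1})+(m_{i+1}-qm_i),\\
N_{i+1}-qN_i&=(N_i-qN_{i-1})+(n_{i+1}-qn_i).
\end{align*}
Suppose that $n_{i+1}/n_i$ and $R_i$ are at least $q$ for $i=i_0$, and that $m_{i+1}/m_i\ge q$ for all $i>i_0$. Then $R_i\ge q$ for all $i\ge i_0$. The same holds with all inequalities reversed. We apply this three times.

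First, $n_2/n_1=(d+1)/2$, $R_1=(d+3)/2$ and $m_{i+1}\le dm_i$. So
\begin{equation}\label{eq:Rup}
R_i\le d\qquad(i\ge1).
\end{equation}

Second, let $d\ge6$. We have $n_3/n_2=\frac{2d+1}3$ and $R_2=\frac{2d}3+\frac{10}{3(d+3)}$. Also $m_{i+1}\ge\eta_im_i$ by Lemma~\ref{lem:exp}. With \eqref{eq:eta} this gives
\begin{equation}\label{eq:R6}
R_i\ge\max\{13/3,\ 2d/3\}\qquad(d\ge6,\ i\ge2).
\end{equation}

Third, let $d=5$. The first values are
\[
\begin{array}{c|rrrrrrr}
i&1&2&3&4&5&6&7\\\hline
m_i&5&10&40&150&624&2580&11160\\
n_i&5&15&55&205&829&3409&14569\\
N_i&5&20&75&280&1109&4518&19087
\end{array}
\]
Witt's formula gives $5^i-\frac54\,5^{i/2}\le im_i\le5^i$. So $m_{i+1}/m_i\ge\frac{35}8\bigl(1-\frac1{500}\bigr)>4.21$ for $i\ge7$. Hence
\begin{equation}\label{eq:R5}
R_5>4,\qquad R_i\ge4.21\quad(i\ge6)\qquad\text{for }d=5.
\end{equation}

\subsection*{Case 1: $d=5$ and $3\le c\le6$}

Take the following values. The entries for $\sigma$ and $\kappa$ are truncated.
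\[
\begin{array}{c|rr|c|rrrr}
c&\sigma&\kappa&\xi&y&\theta_0&\theta_1&\theta_2\\\hline
3&17.54&18.72&3&4&0.8&11.3&11.3\\
4&65.17&69.91&4&15&2.5&36&42\\
5&274.51&277.24&4&85&17&140&180\\
6&1150.18&1129.40&4&380&80&580&750
\end{array}
\]
Conditions (C1)--(C6) follow by substitution, using $\eta_1=2$, $\eta_2=4$, $\eta_3=3.75$ and $\eta_4,\eta_5\ge3.55$.

\medskip
In the remaining two cases we divide $\sigma,\kappa,n_i,y,\theta_0,\theta_1,\theta_2$ by $N$ and keep their names. Put $t=\sqrt{R_{c-1}}-1$. In both cases $R_{c-2}\ge4$. Using also \eqref{eq:Rup}, we have
\[
\kappa=t,\quad \sigma=t^2,\quad n_{c-1}=1-\frac1{R_{c-2}}\le1-\frac1d,\quad
n_i\le\frac14\ \ (i\le c-2),\quad t(t+2)\le d-1 .
\]

\subsection*{Case 2: $d=5$ and $c\ge7$}

By \eqref{eq:Rup} and \eqref{eq:R5} we have $1.05\le t\le1.24$. Also $n_1\le5/4518<0.002$. Take
\[
y=t-0.7,\qquad \theta_0=y/4.7,\qquad \theta_1=(t^2+0.002)/2,\qquad \theta_2=t-0.35 .
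\]
Then $0<\theta_0<\theta_1<\theta_2$ on this interval, and (C1) and (C4) are immediate.

\begin{itemize}
\item (C2) holds because $t^2+2y-0.002-4.7y=t^2-2.7t+1.888$ has negative discriminant.
\item (C3) follows from $4(t-0.7)/4.7\le t^2-0.8$. This holds at $t=1.05$, and the right side grows faster than the left.
\item (C5) holds because $2.55\,\theta_1\ge1.275\,t^2\ge t^2+\frac14$.
\item (C6) follows from $3.55(t-0.35)\ge1.5t^2+0.801$. By convexity it suffices to check the two endpoints. There the left side is $2.485$ and $3.1595$, and the right side is $2.45475$ and $3.1074$.
\end{itemize}

\subsection*{Case 3: $d\ge6$}

By \eqref{eq:R6} we have $t\ge1.08$. Take
\[
y=\frac{2t-1}4,\qquad \theta_0=\frac{2t-1}{4(2t+3)},\qquad \theta_1=\theta_2=\frac{6t-1}8 .
\]
Then $0<\theta_0<\frac14<\theta_1$, and (C1) is an equality. Condition (C2) follows from
\[
t^2+2y-\tfrac14=\tfrac14(2t-1)(2t+3).
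\]

Since $\xi\le d-1$, condition (C3) follows from $(d-1)\theta_0\le t^2-1+1/d$. For $d=6$ this holds because
\[
5\theta_0\le\frac{2t-1}4\le t^2-\frac56\qquad(t\ge1.08).
\]
For $d\ge7$, \eqref{eq:R6} gives $d-1\le\frac32(t+1)^2-1\le\frac38(2t+1)(2t+3)$. So $(d-1)\theta_0\le\frac3{32}(4t^2-1)$, and it suffices that
\[
\tfrac58t^2\ge\tfrac{29}{32}-\tfrac1d.
\]
This holds for $d=7$, where $t\ge1.16$, and for $d\ge8$, where $t\ge1.3$.

We have $\eta_1=\frac12(d-1)$, and $\eta_i-1\ge\frac23(d-1)$ for $i\ge2$ by \eqref{eq:eta}. So (C4)--(C6) all follow from
\begin{equation}\label{eq:last}
(d-1)\,\frac{6t-1}8\ge\max\bigl\{2t^2+\tfrac12,\ \tfrac32(t^2+1)\bigr\}.
\end{equation}

For $1.08\le t\le1.45$ use $d-1\ge5$. By convexity it suffices to check the two endpoints, where the inequality reads $3.425\ge3.2496$ and $4.8125\ge4.705$.

For $t\ge1.45$ the maximum is $2t^2+\frac12$. Using $d-1\ge t(t+2)$, inequality \eqref{eq:last} reduces to $6t^3-5t^2-2t-4\ge0$. This cubic is positive at $1.45$ and increasing beyond that point. \qed

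\section{Proof of Theorem~\ref{thm:B}}

Here $d\ge2$ and $g=1$. Write $\alpha_c=\na(F_{c,d})$.

\emph{Lower bound.}
Let $k\in\KK$. There are at least $p^{k(n-k)}$ ideals of index $p^{N+k}$ between $p\Lambda_1$ and $\Lambda_1$. They contribute at least $1/p$ to the local factor at $s=\alpha$. Since $\sum_p1/p$ diverges, $\alpha_c\ge\alpha>\sigma$.

By Witt's formula $m_{i+1}/m_i\to d$. Hence $n_{i+1}/n_i\to d$ and $N_{i+1}/N_i\to d$. The lower bound follows from
\[
\frac\sigma n=\frac{\sqrt{N_c/N_{c-1}}-1}{\sqrt{N_c/N_{c-1}}+1}.
\]

\emph{Upper bound.}
Let $c\ge4$ and $d\le s\le n$, and put $\theta=(n-s)^2/\bigl(4(n-d)\bigr)$. We claim that
\begin{equation}\label{eq:rec}
s-(d-1)\theta\ge\alpha_{c-1}\quad\Longrightarrow\quad\alpha_c\le s .
\end{equation}

Assume the inequality on the left. By convexity, $f_s(r)\le\theta(r-d)$ for $d\le r\le n$. Let $J=J(I)$ be as in the proof of Proposition~\ref{prop:main}. Lemmas~\ref{lem:type} and~\ref{lem:sub} give
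\[
\sum_jf_s\bigl(r_j(J/XJ)\bigr)\le\theta\mu(J)\le(d-1)\theta\ind J.
\]
Since $g=1$, the elements $x_\nu$ generate $L$. So $J/L_c$ is an ideal of $\ff_{c-1,d}\otimes\Z_p$.

Fix $\varepsilon>0$, and let $p$ be so large that $8p^{-\varepsilon}\le\frac12$. By \eqref{eq:birk}, the ideals $I$ with $J(I)=J$ contribute at most $2|L:J|^{-\alpha_{c-1}-\varepsilon}$ to the local factor at $s+\varepsilon$. Those with $J(I)=L$ contain $L'$. Hence
\[
\nz_{F_{c,d},p}(s+\varepsilon)-1\le\bigl(\nz_{\Z^d,p}(s+\varepsilon)-1\bigr)+2\bigl(\nz_{F_{c-1,d},p}(\alpha_{c-1}+\varepsilon)-1\bigr).
\]
The right side is summable over $p$, because $\na(\Z^d)=d\le s$. By (F2) this proves \eqref{eq:rec}.

Let $\tau=\limsup_c\alpha_c/n_c$, so that $0<\tau\le1$. Suppose that $4\tau>d(1-\tau)^2$. Then some $\tau'\in(0,\tau)$ satisfies
\[
\tau'-\frac{d-1}4(1-\tau')^2>\frac\tau d .
\]
Since $n_{c-1}/n_c\to1/d$, the number $s=\tau'n_c$ satisfies the hypothesis of \eqref{eq:rec} for all large $c$. This gives $\tau\le\tau'$, a contradiction.

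Hence $4\tau\le d(1-\tau)^2$. Equivalently $(1+\tau)^2\le(d+1)(1-\tau)^2$, which is the stated upper bound. \qed

\end{document}
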